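\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{de}{Definition}[section]
\newtheorem{pr}[de]{Proposition}
\newtheorem{lem}[de]{Lemma}
\newtheorem{cor}[de]{Corollary}
\newtheorem{thm}[de]{Theorem}
\newtheorem{rem}[de]{\it Remark}
\newcommand{\bpf}{\noindent{\it Proof.~~}}
\newcommand{\epf}{\hfill$\square$\medskip}
\newcommand{\ot}{\otimes}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\C}{\mathbb C}
\newcommand{\bp}{\mathbf p}
\newcommand{\hT}{\widehat T}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\id}{\mathrm{id}}

\title{\large\bf TYPE I QUANTUM GROUPS AND THE FIBRES\\
OF QUANTUM HOPF FIBRATIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A compact quantum group is proven to be a twisted Drinfeld--Jimbo deformation
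of a compact connected Lie group whenever its polynomial algebra has no zero
divisors, its $C^*$-algebra is separable and of type I, and the
finite-dimensional irreducible $*$-representations of this algebra are
characters forming a torus. This is a converse to Soibelman's theorem. Among
compact quantum groups without zero divisors, only $SU_q(2)$ is shown to be a
non-classical fibre of a Vaksman--Soibelman sphere. Without any assumption on
zero divisors, every compact quantum group acting freely on a Heegaard quantum
sphere is shown to be classical.
\end{abstract}

\section*{Introduction}

The topology of a compact group leaves little freedom for its multiplication.
The only spheres of positive dimension that are groups are $S^1$ and $S^3$.
They are also the only non-trivial compact connected Lie groups acting freely
on a sphere, and they give the complex and the quaternionic Hopf fibrations.

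In \cite{hms}, Hajac, Matthes and Szyma\'nski study the Hopf fibration of the
quantum 3-sphere $S^3_{pq}$ glued from two quantum solid tori. They list the
irreducible $*$-representations of its algebra, and use the classical points to
tell it from $SU_q(2)$. Here we ask how much such a list determines. Which
quantum spheres are quantum groups, and which quantum groups can be their
fibres? The $C^*$-algebra of a fibre is a quotient of that of the sphere. Hence
both questions lead to one problem: to recognise a compact quantum group from
the representation theory of its $C^*$-algebra.

Let $K_q$, $0<q<1$, be the Drinfeld--Jimbo deformation of a compact connected
Lie group $K$. By Soibelman's theorem \cite{so}, $C(K_q)$ is of type I, and its
finite-dimensional irreducible $*$-representations are the points of a maximal
torus. Also, $\cO(K_q)$ has no zero divisors \cite{jo}, which reflects the
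connectedness of $K$. Our main result (Theorem~\ref{main}) is the converse:
\emph{every compact quantum group with a separable $C^*$-algebra and these three
properties is a twisted $q$-deformation of a compact connected Lie group.}
We assume nothing about fusion rules, braidings or finite generation. The root
system and the deformation parameters come out of the proof.

The earlier results on this problem known to us exclude particular algebras:
quantum tori and Podle\'s spheres \cite{sol}, the quantum disc \cite{ks}, and
extensions of commutative algebras by finite sums of algebras of compact
operators \cite{cks}. They do not reach algebras with a continuum of
infinite-dimensional irreducible representations, such as $C(S^3_{pq})$ or
$C(SU_q(2))$. The known classification theorems start from more algebraic data.
They prescribe the fusion rules \cite{ba,ny2}, or begin with a pointed Hopf
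algebra \cite{as}. Note that the $C^*$-algebra cannot determine $q$ \cite{gi}.

Throughout the paper, $\cO(G)$ is the Hopf $*$-algebra of a compact quantum
group $G$, $C(G)$ is its enveloping $C^*$-algebra, and $L^\infty(G)$ is the von
Neumann algebra generated in the GNS representation of the Haar state. Classical
points are one-dimensional $*$-representations. The letter $C$ stands for
constants that may change from line to line.

First, we fix the notation and describe the twisted deformations. We begin the
main part of the paper by showing that the modular group of the Haar state has
ground states, and we derive from this a theory of highest weights. Next, we
prove that the ideal of functions vanishing at the classical points decays
exponentially along large highest weights, whereas highest weight coefficients
decay at most exponentially. This produces enough skew-primitive functionals to
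generate the dual of $G$, and polynomial growth forces on them the
Drinfeld--Jimbo relations. Finally, we apply the theorem to quantum spheres.

Several tools are borrowed. The map $\Lambda$ of Section~2 is Izumi's Poisson
integral \cite{iz}. That the maximal Kac subgroup governs large
corepresentations is the theme of \cite{to,ny3}, and estimates for highest
weight projections of known quantum groups appear in \cite{vv}. The last step,
from growth to a Cartan matrix, follows Rosso \cite{ro} and
Andruskiewitsch--Schneider \cite{as}. We do not know whether the absence of
zero divisors can be dropped from the main theorem (see Remark~\ref{open}).

\section{Preliminaries}

\subsection{Compact quantum groups}

We refer to \cite{nt} for the following facts. Write $\cO=\cO(G)$, and let $h$
be the Haar state. Corepresentations are finite-dimensional and unitary. We use
one letter $v$ for a corepresentation and for its Hilbert space. The
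coefficients are $v_{\xi\eta}$, or $v_{ab}$ in an orthonormal basis $\{e_a\}$,
and $(v\ot w)_{\xi\ot\xi',\eta\ot\eta'}=v_{\xi\eta}w_{\xi'\eta'}$. An element
$X$ of the $*$-algebra $\cU$ of linear functionals on $\cO$ acts on every
corepresentation, and $\Delta X$ describes its action on tensor products.

The Woronowicz character $\rho\in\cU$ is positive and group-like, and
$S^2X=\rho X\rho^{-1}$. We put $d(v)=\Tr_v\rho=\Tr_v\rho^{-1}$, and always
choose bases with $\rho e_a=\rho_ae_a$. The conjugate corepresentation is
$\bar v_{ab}=(\rho_a/\rho_b)^{1/2}v_{ab}^*$, and the vector
$\sum_a\rho_a^{1/2}e_a\ot\bar e_a\in v\ot\bar v$ is invariant. The coefficients
of inequivalent irreducibles are orthogonal, and for an irreducible $v$,
\begin{equation}\label{schur}
h(v_{ab}v_{a'b'}^*)=\delta_{aa'}\delta_{bb'}\frac{\rho_b}{d(v)},\qquad
h(v_{ab}^*v_{a'b'})=\delta_{aa'}\delta_{bb'}\frac{\rho_a^{-1}}{d(v)}.
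\end{equation}
Furthermore,
\begin{equation}\label{kms}
h(v_{ab}x)=\rho_a\rho_b\,h(xv_{ab}),\qquad x\in L^\infty(G).
\end{equation}
Every $Y\in\End_G(z\ot v)$ satisfies $\Tr(\rho Y)=\Tr(\rho^{-1}Y)$ and
\begin{equation}\label{ptr}
(\id\ot\Tr)\big((1\ot\rho)Y\big)\in\End_G(z),\qquad
(\Tr\ot\id)\big((\rho^{-1}\ot1)Y\big)\in\End_G(v).
\end{equation}
We use the norm $\|x\|_2=h(xx^*)^{1/2}$, so that $\|xy\|_2\le\|x\|_2\|y\|$.

\subsection{Classical points}

Call $v_{ab}$ \emph{off-diagonal} if $\rho_a\ne\rho_b$. The off-diagonal
coefficients generate a Hopf $*$-ideal $I$. They generate it already as a right
ideal: if $v_{ab}$ is off-diagonal, then so is $w_{ij}$ or $w_{ij}v_{ab}$.

\begin{lem}\label{kac}
If $C(G)$ is of type I and its finite-dimensional irreducible
$*$-representations are one-dimensional, then $\cO/I=\cO(T)$, where $T$ is the
group of classical points.
\end{lem}
\bpf
For a classical point $\chi$, the unitarity of $\chi(v)$ and $\chi(\bar v)$
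shows that $\chi(v)$ commutes with $\rho$. Thus $\chi(I)=0$. On $\cO/I$ we have
$S^2=\id$, so its Haar state is a faithful trace. The von Neumann algebra
generated by this trace is finite and of type I. Hence finite-dimensional
$*$-representations separate the elements of $\cO/I$, and $\cO/I$ is commutative.
\epf

\begin{de}
We call $G$ \emph{toral} if $C(G)$ is separable, satisfies the assumptions of
Lemma~\ref{kac}, and $T$ is a torus. We call $G$ \emph{integral} if $\cO$ has
no zero divisors.
\end{de}

Let $G$ be toral. A corepresentation splits into weight spaces $v[\nu]$,
$\nu\in\hT$, and we take bases of weight vectors $e_a\in v[\nu_a]$. The algebra
homomorphisms $g:\cO/I\to\C$ form the complex torus $T_\C\subseteq\cU$, and $g$
acts on $v[\nu]$ by a scalar $\nu(g)$. In particular, $\rho\in T_\C$. We grade
$\cO$ by $\deg v_{ab}=\nu_a-\nu_b$. Then $\cO/I$ lies in degree zero, so every
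degree $\alpha$ occurring in $I/I^2$ satisfies $\alpha(\rho)\ne1$.

\subsection{Twisted $q$-deformations}

Let $K$ be a compact connected Lie group with a maximal torus $T$, simple roots
$\alpha_i$, and Cartan matrix $a_{ij}=\langle\alpha_j,\alpha_i^\vee\rangle$.
Choose $q_i\in(0,1)$ and $\tau_i\in T$ such that
\begin{equation}\label{data}
q_i^{a_{ij}}=q_j^{a_{ji}},\qquad \alpha_i(\tau_i)=1,\qquad
\alpha_i(\tau_j)\alpha_j(\tau_i)=1.
\end{equation}
Put $g_i=q_i^{-\alpha_i^\vee}\tau_i\in T_\C$ and $q_{ij}=\alpha_j(g_i)$. Let
$\mathcal C$ be the category of finite-dimensional unitary $T$-modules equipped
with operators $E_i$ that raise weights by $\alpha_i$ and satisfy
\begin{equation}\label{rel}
E_iE_j^*-q_{ij}^{-1}E_j^*E_i=\delta_{ij}(g_ig_i^*-1).
\end{equation}
The tensor product is given by $\Delta E_i=E_i\ot g_i+1\ot E_i$.

\begin{de}
We call $G$ a \emph{twisted $q$-deformation} of $K$ if its category of
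corepresentations, together with the forgetful functor, is such a category
$\mathcal C$.
\end{de}

For $\tau_i=1$ this is the Drinfeld--Jimbo deformation, with one parameter for
each simple factor. Other choices include the twists of \cite{ls} and
\cite{ny1}. If $\dim T=1$, the list consists of $U(1)$, $SU_q(2)$ with
$0<|q|<1$, and $SO_q(3)$ with $0<q<1$. Negative $q$ corresponds to $\tau_1=-1$.

\begin{lem}\label{cat}
The simple objects of $\mathcal C$ are labelled by the dominant weights of $K$,
and have the same $T$-characters as the irreducible representations of $K$.
\end{lem}
\bpf
Choose functions $\phi_i:\hT\to U(1)$ such that
$\phi_i(\nu+\alpha_j)/\phi_i(\nu)$ equals $\alpha_j(\tau_i)^{-1}$ for $j<i$ and
$1$ for $j\ge i$. For $E_i'=E_i|g_i|^{-1/2}\phi_i$, the relations (\ref{rel})
become
\[
[E_i',E_j'^*]=\delta_{ij}\,q_i^{-2}(|g_i|-|g_i|^{-1}).
\]
Up to normalisation, these are the Drinfeld--Jimbo relations other than the
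Serre relations. A simple object is determined by its highest weight, which is
dominant by the rank one theory. Every dominant weight is realised by the
corresponding unitary $U_q(\mathfrak g)$-module.
\epf

\subsection{Two algebraic facts}\label{facts}

The first fact is Hopf's lemma. If $U,V$ are non-zero finite-dimensional
subspaces of a complex algebra without zero divisors, then
$\dim UV\ge\dim U+\dim V-1$. Indeed, the kernel of $U\ot V\to UV$ misses the
Segre variety.

The second is due to Rosso (\cite[Lemmas 14 and 20]{ro}, see also \cite{as}).
Consider the braiding $x_i\ot x_j\mapsto q_{ij}x_j\ot x_i$ on $\C^2$, where
$q_{11},q_{22}$ are positive and different from $1$. The rank of its $k$-th
quantum symmetriser is the dimension of the $k$-th component of its Nichols
algebra. If these ranks grow at most polynomially, then
$q_{12}q_{21}=q_{11}^{-a}$ for an integer $a\ge0$.

\section{Ground states and highest weights}

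Assume that $C(G)$ is separable and of type I. Then
\[
L^\infty(G)=\int^\oplus B(\cH_s)\,ds,\qquad h(x)=\int\Tr(D_sx_s)\,ds,
\]
where the $D_s$ are positive injective trace class operators. After discarding
a null set, each $\cH_s$ carries an irreducible $*$-representation of $C(G)$,
and (\ref{kms}) gives
\begin{equation}\label{D}
D_sv_{ab}=\rho_a\rho_b\,v_{ab}D_s.
\end{equation}
Let $\cH_s^0$ be the finite-dimensional eigenspace of the largest eigenvalue of
$D_s$, and let $P_0\in L^\infty(G)$ be the projection onto these spaces.

For a corepresentation $v$, let $t(v)$ be the largest eigenvalue of $\rho$, and
let $v^+$ and $v^-$ be the eigenspaces of the largest and the smallest
eigenvalue. Let $p_v$ be the projection onto $v^+$, and put
\[
r(v)=\dim v^+,\qquad m(v)=\frac{d(v)}{r(v)t(v)}\ge1.
\]
We write $a\in v^\pm$ for $e_a\in v^\pm$. By (\ref{D}),
$v(\rho\ot D_s)=(\rho^{-1}\ot D_s)v$. Comparing the top eigenspaces, we obtain:

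\begin{lem}\label{weyl}
The smallest eigenvalue of $\rho$ on $v$ is $t(v)^{-1}$, $\dim v^-=r(v)$, and
$v$ restricts to a unitary $W_v:v^+\ot\cH_s^0\to v^-\ot\cH_s^0$.
\end{lem}

Let $P\in L^\infty(G)$ be the projection onto the common kernel of all $v_{ab}$
with $b\in v^+$ and $a\notin v^-$, where $v$ is arbitrary. Then $P\ge P_0$, so
$\kappa:=h(P)>0$. Considering tensor products $v'\ot v$, we see that the range
of $P$ is invariant under $v_{ab}$ for $a\in v^-$, $b\in v^+$. Therefore
\begin{equation}\label{sub}
v^*(1\ot P)v\ge p_v\ot P.
\end{equation}
Define unital completely positive maps and numbers
\[
\Phi_v(x)=\frac1{r(v)}\sum_{b\in v^+}\sum_av_{ab}^*xv_{ab},\qquad
\delta(v)=1-h(\Phi_v(P)).
\]
We have $\Phi_v(P)\ge P$ and $\Phi_{v\ot w}=\Phi_w\circ\Phi_v$. Also, $\Phi_v$
is a convex combination of the maps $\Phi_z$, where $z$ runs over the
irreducible summands of $v$ with $t(z)=t(v)$.

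\begin{lem}\label{abs}
There are irreducible $z$ with $\delta(z)$ arbitrarily small.
\end{lem}
\bpf
Let $\Phi=\sum_zc_z\Phi_z$ be a convex combination over all irreducibles, with
all $c_z>0$. It suffices to show that $h(\Phi^n(1-P))\to0$. Fix $s$ and omit it.
By (\ref{D}),
\[
B:=\Phi(D)-D=\sum_z\frac{c_z}{r(z)}\sum_{b\in z^+}\sum_a
(\rho_at(z)-1)\,z_{ab}^*z_{ab}D .
\]
Thus $B$ is positive, commutes with $D$, and its kernel is the range of $P$.
By telescoping, $\sum_n\Phi^n(B)\le\|D\|$.

Let $E$ be the spectral projection of $D$ for $[\varepsilon,\infty)$. It has
finite rank, so $E(1-P)\le CB$. Its range is invariant under all $z_{ab}$ with
$b\in z^+$, so $E\Phi^n(1-P)E=E\Phi^n(E(1-P))E$. Hence the series
$\sum_nE\Phi^n(1-P)E$ converges. As $\varepsilon>0$ is arbitrary,
$\Phi^n(1-P)\to0$ weakly in every fibre. Dominated convergence ends the proof.
\epf

Let $\bp\in\cU$ act as $p_z$ on every irreducible $z$. The next lemma says that,
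for small $\delta(z)$, the top vectors of the summands of $z\ot v$ are close to
$z^+\ot v$.

\begin{lem}\label{split}
For every irreducible $z$, we have $m(z)\le1/\kappa$. For every corepresentation
$v$ and every $x\in I$, there are constants independent of $z$ such that
\begin{align}
\Tr_{z\ot v}\big((\bp-p_z\ot1)^2\big)&\le C_v\,r(z)\delta(z),\label{as}\\
\sum_{a,b\in z^+}\|z_{ab}x\|_2^2&\le C_x\,r(z)\delta(z).\label{om}
\end{align}
\end{lem}
\bpf
For $b\in z^+$ we have $\sum_{a\in z^-}z_{ab}^*z_{ab}\ge P$. Applying $h$ and
(\ref{schur}) gives $1/m(z)\ge\kappa$.

Put $\Lambda_v(y)=(\id\ot h)(v^*(1\ot y)v)$. By (\ref{kms}) and unitarity,
\[
\Tr(\rho\Lambda_v(y))=\sum_{a,b}\rho_a^{-1}h(v_{ab}v_{ab}^*y)=d(v)h(y).
\]
On $z\ot v$, write $\Lambda=\Lambda_{z\ot v}(P)$, $e=p_z\ot1$, and
$\tau=\Tr(\rho\,\cdot)/(r(z)t(z)d(v))$. Then
\[
\tau(e)=1,\qquad\tau(\Lambda)=\kappa m(z)\le1,\qquad
\tau(e\Lambda)=\frac{\Tr(\rho\Lambda_v(\Phi_z(P)))}{d(v)}=1-\delta(z).
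\]
Hence $\tau((1-e)\Lambda)\le\delta(z)$. By (\ref{sub}), $\Lambda\ge\kappa\bp$,
so $\tau((1-e)\bp)\le\delta(z)/\kappa$. The bound $m\le1/\kappa$ for the
summands of $z\ot v$ gives $\tau(\bp)\ge\tau(\Lambda)\ge1-\delta(z)$. Therefore
\[
\tau((e-\bp)^2)=1-\tau(\bp)+2\tau((1-e)\bp)\le3\delta(z)/\kappa.
\]
An irreducible summand $w$ of $z\ot v$ satisfies $z\subseteq w\ot\bar v$. Thus
$\rho\ge t(z)/t(v)$ on the ranges of both $\bp$ and $e$, and (\ref{as}) follows.

It suffices to prove (\ref{om}) for an off-diagonal $x=v_{ij}$. Put $y=z\ot v$,
$\xi_a=e_a\ot e_i$, $\eta_b=e_b\ot e_j$. The vectors $\bp\xi_a$ and $\bp\eta_b$
lie in summands with different values of $t$, so
\[
z_{ab}v_{ij}=y_{(1-\bp)\xi_a,\eta_b}+y_{\bp\xi_a,(1-\bp)\eta_b}.
\]
The unitarity of $y$ and $\bar y$ gives
\[
\sum_b\|y_{(1-\bp)\xi_a,\eta_b}\|_2^2\le\|(1-\bp)\xi_a\|^2,\qquad
\sum_a\|y_{\bp\xi_a,(1-\bp)\eta_b}\|_2^2\le
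\frac{\rho_j}{\rho_i}\|(1-\bp)\eta_b\|^2.
\]
Now sum over the remaining index and use (\ref{as}).
\epf

\begin{thm}\label{hw}
Let $G$ be toral and integral. For every irreducible $v$, the space $v^+$ is
one-dimensional, and its weight determines $v$.
\end{thm}
\bpf
Fix $\mu\in\hT$. Let $v,v'$ be irreducible, and let $\xi\in v^+$,
$\xi'\in v'^+$ be unit vectors of weight $\mu$. We first show that the
normalised traces
\begin{equation}\label{const}
\frac1{\dim\cH_s^0}\Tr_{\cH_s^0}(v'_{a'\xi'}v_{a\xi}^*),\qquad
a\in v^-,\ a'\in v'^-,
\end{equation}
do not depend on $s$.

Write $w^{++}$ for the matrix $(w_{ab})_{a,b\in w^+}$. For irreducible $w,w'$
and a linear map $Z:w^+\to w'^+$, it follows from (\ref{schur}) that the squared
$\|\cdot\|_2$-norms of the entries of $w'^{++}Z-Zw^{++}$ add up to at least
$2\kappa\|Z-Z_0\|_{HS}^2$. Here $Z_0$ is the scalar part of $Z$ if $w=w'$, and
zero if $w,w'$ are inequivalent.

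Let $X:v^+\to v'^+$ be the rank one operator sending $\xi$ to $\xi'$. It
commutes with $T$, so the entries of $v'^{++}X-Xv^{++}$ lie in $I$. Apply the
above inequality to the blocks of $1\ot X:(z\ot v)^+\to(z\ot v')^+$. By
(\ref{om}), there is an intertwiner $Y:z\ot v\to z\ot v'$ whose restrictions
$Y^\pm$ to the top and bottom spaces satisfy
\[
\|1\ot X-Y^+\|_{HS}^2\le Cr(z)\delta(z),\qquad
W_{z\ot v'}(Y^+\ot1)W_{z\ot v}^*=Y^-\ot1 .
\]
Now $W_{z\ot v}=W_zW_v$, and $W_z$ is unitary. Hence the normalised partial
trace over $z^-\ot\cH_s^0$ of $W_{z\ot v'}(1\ot X\ot1)W_{z\ot v}^*$ is the
matrix (\ref{const}). Thus this matrix is within $C\delta(z)^{1/2}$ of the
normalised partial trace of $Y^-$, which does not depend on $s$.
Lemma~\ref{abs} proves the claim.

Next, consider all elements $v_{a\xi}$, where $v$ runs over the irreducibles,
$a\in v^-$, and $\xi$ runs over an orthonormal basis of $v^+[\mu]$. They are
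orthogonal, with $\|v_{a\xi}\|_2^{-2}=r(v)m(v)$. By the claim, the Gram matrix
of the elements $v_{a\xi}P_0$ is $h(P_0)$ times (\ref{const}). Its rank is at
most $N=(\dim\cH^0_s)^2$, for any one fixed $s$. Right multiplication by $P_0$
is a contraction, and $\sum_a\|v_{a\xi}P_0\|_2^2=h(P_0)$. Therefore
\[
h(P_0)\sum_vr(v)\dim v^+[\mu]\le
\sum_{v,a,\xi}\frac{\|v_{a\xi}P_0\|_2^2}{\|v_{a\xi}\|_2^2}\le N.
\]

Let $\mathcal L_\mu$ be the span of the coefficients $v_{\eta\xi}$ with $v$
irreducible, $\eta\in v^+$ and $\xi\in v^+[\mu]$. Its dimension is
$\sum_vr(v)\dim v^+[\mu]$, which we have bounded independently of $\mu$. On the
other hand, $\mathcal L_\mu\mathcal L_{\mu'}\subseteq\mathcal L_{\mu+\mu'}$. If
$\dim\mathcal L_\mu\ge2$, Hopf's lemma gives $\dim\mathcal L_{n\mu}\ge n+1$ for
all $n$. Hence $\dim\mathcal L_\mu\le1$, which is the assertion.
\epf

\section{Decay at the classical points}

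In this section and the next, $G$ is toral and integral. Let
$\Gamma\subseteq\hT$ be the set of weights of the spaces $v^+$, with $v$
irreducible. For $\mu\in\Gamma$, let $V_\mu$ be the corresponding irreducible
and $e_\mu\in V_\mu^+$ a unit vector. We write $m(\mu)$, $\delta(\mu)$ for
$m(V_\mu)$, $\delta(V_\mu)$. The \emph{depth} of a vector in
$V_\mu[\mu-\beta]$ is $\beta(\rho)\ge1$. Thus
\begin{equation}\label{m}
m(\mu)=\sum_\beta\dim V_\mu[\mu-\beta]\,\beta(\rho)^{-1}\le1/\kappa.
\end{equation}

The vector $e_\mu\ot e_{\mu'}$ generates a copy of $V_{\mu+\mu'}$, so $\Gamma$
is a monoid. Denote by $\Pi$ the projection onto this copy. Let
$\cA_{\mu,\beta}$ be the space of coefficients $(V_\mu)_{\xi e_\mu}$ with
$\xi\in V_\mu[\mu-\beta]$. Then
\begin{equation}\label{A}
\|(V_\mu)_{\xi e_\mu}\|_2^2=\frac{\|\xi\|^2}{m(\mu)},\qquad
(V_\mu)_{\xi e_\mu}(V_{\mu'})_{\xi'e_{\mu'}}
=(V_{\mu+\mu'})_{\Pi(\xi\ot\xi'),\,e_\mu\ot e_{\mu'}}.
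\end{equation}
As $\cO$ has no zero divisors, $\dim V_\mu[\mu-\beta]$ does not decrease when
an element of $\Gamma$ is added to $\mu$. The same follows for $\dim V_\mu$ and
$m(\mu)$. Also, $\delta(\mu'+\mu)\le\delta(\mu)$, because
$\Phi_{V_{\mu'}}(P)\ge P$.

By (\ref{as}), if $\delta(\mu)$ is small enough, depending on $v$, then the
$T$-invariant projections $\bp$ and $p_{V_\mu}\ot1$ are at distance less
than~$1$. Their ranges are then isomorphic $T$-modules, so
\begin{equation}\label{fus}
V_\mu\ot v\cong\bigoplus_iV_{\mu+\nu_i},
\end{equation}
where the $\nu_i$ are the weights of $v$, with multiplicities.

Fix a self-conjugate $u$ that contains the trivial corepresentation and whose
weights generate $\hT$. Let $|\cdot|$ be the corresponding word length. By
Lemma~\ref{abs} and (\ref{fus}), we can fix $\lambda\in\Gamma$ such that
$\lambda+\nu\in\Gamma$ for $|\nu|\le1$. Then
\begin{equation}\label{cone}
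n\lambda+\nu\in\Gamma\quad\text{whenever}\quad|\nu|\le n.
\end{equation}
In particular, $\delta(n\lambda+\nu)\to0$ for every fixed $\nu$. By (\ref{fus}),
an irreducible with a weight $\nu$ is contained in
$\bar V_{n\lambda}\ot V_{n\lambda+\nu}$ for large $n$. Hence the coefficients
of the $V_{\lambda+\nu}$, $|\nu|\le1$, generate $\cO$ as a $*$-algebra, and
$\cO$ is finitely generated.

Let $L$ be the intertwiner of $V_\mu\ot v$ that acts on each summand
$V_{\mu+\nu}$ as the scalar $\nu(\rho)$.

\begin{lem}\label{depth}
Fix $v$, $R\ge1$ and $\nu\in\hT$. There are $C$ and $k$ such that, for large
$n$ and for unit weight vectors $\xi\in V_{n\lambda+\nu}$ of depth at most $R$
and $\eta\in v$,
\[
\|(L-1\ot\rho)(\xi\ot\eta)\|^2\le
C\big(m((n+k)\lambda)-m((n-k)\lambda)\big).
\]
\end{lem}
\bpf
We may assume that $v$ is self-conjugate and $\rho$ is not scalar on it. Let
$\gamma$ be the smallest ratio $\rho_i/\rho_j$ greater than $1$. Let
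$\varepsilon_R(\mu)$ be the maximum of the left-hand side for $\xi\in V_\mu$,
with $\varepsilon_R=0$ for $R<1$. We claim that, whenever (\ref{fus}) holds at
$\mu$ and at all $\mu+\nu_i$,
\begin{equation}\label{rec}
\varepsilon_R(\mu)\le C\max_i|m(\mu+\nu_i)-m(\mu)|
+C\max_i\varepsilon_{R/\gamma}(\mu+\nu_i).
\end{equation}
A bounded number of iterations, together with (\ref{cone}) and the monotonicity
of $m$, then proves the lemma.

For an eigenvalue $\sigma$ of $L$, let $p(i,\sigma)$ be the squared norm of the
component of $\xi\ot e_i$ in the corresponding eigenspace. By (\ref{ptr}), the
operator $(\id\ot\Tr)((1\ot\rho)L)$ is a scalar, and by (\ref{fus}) this scalar
is $\sum_i\rho_i^2\,m(\mu+\nu_i)/m(\mu)$. Evaluating at $\xi$, we get
\[
\sum_{i,\sigma}\rho_i(\sigma-\rho_i)\,p(i,\sigma)
=\sum_i\rho_i^2\Big(\frac{m(\mu+\nu_i)}{m(\mu)}-1\Big).
\]
Hence it is enough to bound $p(i,\sigma)$ for $\sigma<\rho_i$.

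Let $\Psi:V_{\mu+\nu_j}\to V_\mu\ot v$ be an isometric intertwiner with
$\rho_j<\rho_i$. The weight vector $\zeta=\Psi^*(\xi\ot e_i)$ has depth at most
$R/\gamma$. The formula
\[
\Psi'\xi'=\sum_l\rho_l^{1/2}\,\Psi^*(\xi'\ot e_l)\ot\bar e_l
\]
defines an intertwiner $V_\mu\to V_{\mu+\nu_j}\ot\bar v$ of norm at most $C$.
On its range, the operator $L$ of this tensor product equals $\rho_j^{-1}$,
whereas $\rho\bar e_i=\rho_i^{-1}\bar e_i$. Therefore
\[
\rho_i^{1/2}\|\zeta\|^2=|\langle\zeta\ot\bar e_i,\Psi'\xi\rangle|
\le C\,\varepsilon_{R/\gamma}(\mu+\nu_j)^{1/2}\|\zeta\|.
\]
This proves (\ref{rec}).
\epf

Put $f=(V_\lambda)_{e_\lambda e_\lambda}$, so that
$f^n=(V_{n\lambda})_{e_{n\lambda}e_{n\lambda}}$.

\begin{lem}\label{theta}
For $0\ne x\in\cA_{\mu,\beta}$, there is $C$ with $\|f^nx\|_2\ge C^{-n-1}$ for
all $n$. Furthermore, $m((n+1)\lambda)-m(n\lambda)=O(e^{-cn})$ for some $c>0$.
\end{lem}
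\bpf
Left and right multiplication by $f$ are injective maps
$\cA_{\mu,\beta}\to\cA_{\mu+\lambda,\beta}$. By (\ref{m}), the dimensions of
the spaces $\cA_{\mu+n\lambda,\beta}$ are bounded. Replacing $x$ by $f^{n_0}x$
and $\mu$ by $\mu+n_0\lambda$, we may assume that both maps are bijective. Then
$fy=\theta(y)f$ defines an invertible operator $\theta$ on $\cA_{\mu,\beta}$,
and $f^nx=\theta^n(x)f^n$.

On $V_{\mu+n\lambda}\ot V_\lambda$, the projection $\Pi$ is the spectral
projection of $L$ for $\lambda(\rho)$. By Lemma~\ref{depth}, on the weight space
indexed by $\beta$ we have
$\|\Pi(\xi\ot e_\lambda)\|^2\ge(1-\varepsilon_n)\|\xi\|^2$. Here
$\sum_n\varepsilon_n<\infty$, since $m$ is monotone and bounded. By (\ref{A})
and injectivity, it follows that $\|yf^n\|_2\ge C^{-1}\|y\|_2$ for all $n$ and
$y\in\cA_{\mu,\beta}$. Consequently,
\begin{equation}\label{equiv}
C^{-1}\|\theta^nx\|_2\le\|f^nx\|_2\le\|\theta^nx\|_2 .
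\end{equation}
This gives the first assertion.

Now apply (\ref{ptr}) to the projection $\Pi$ in $V_{n\lambda}\ot V_\lambda$
and evaluate at $e_{n\lambda}$:
\[
\frac{m((n+1)\lambda)}{m(n\lambda)}-1=\sum_{i\notin V_\lambda^+}
\frac{\rho_i}{\lambda(\rho)}\,\|\Pi(e_{n\lambda}\ot e_i)\|^2 .
\]
The left-hand side tends to zero. By (\ref{A}), each term on the right is
comparable to $\|f^nx\|_2^2$ with $x=(V_\lambda)_{e_ie_\lambda}$. In a
finite-dimensional space, an orbit $\theta^nx$ that tends to zero does so
exponentially. Thus (\ref{equiv}) gives the second assertion.
\epf

Let $\mathcal M_n(R)$ be the span of the coefficients $(V_\mu)_{\xi\eta}$ with
$|\mu-n\lambda|\le R$ and $\xi,\eta$ of depth at most $R$.

\begin{pr}\label{decay}
For $x\in I^k$ and $R\ge1$, right multiplication by $x$ has norm
$O(e^{-kcn/2})$ on $\mathcal M_n(R)$. Consequently, no non-zero element of any
$\cA_{\mu,\beta}$ lies in $\bigcap_kI^k$.
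\end{pr}
\bpf
By (\ref{m}) and (\ref{schur}), $\mathcal M_n(R)$ has an orthogonal basis of
coefficients $(V_\mu)_{ab}$ whose number and inverse norms are bounded in $n$.
Let $v_{ij}$ be off-diagonal. Then $(V_\mu)_{ab}v_{ij}$ is the coefficient of
$V_\mu\ot v$ at the vectors $e_a\ot e_i$ and $e_b\ot e_j$. By
Lemmas~\ref{depth} and~\ref{theta}, these vectors are within $O(e^{-cn/2})$ of
two different eigenspaces of $L$. The eigenspaces are orthogonal
subcorepresentations, so the coefficient has norm $O(e^{-cn/2})$. The exponent
$c$ depends on neither $v$ nor $R$. As off-diagonal coefficients generate $I$ as
a right ideal, this proves the case $k=1$.

By (\ref{fus}), for every $y\in\cO$ there is $R'$ such that
$\mathcal M_n(R)y\subseteq\mathcal M_n(R')$ for large $n$. The general case
follows by induction on $k$. For the last assertion, note that
$f^n\in\mathcal M_n(1)$ and compare with Lemma~\ref{theta}.
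\epf

\begin{lem}\label{growth}
The algebra $\cO$ has polynomial growth.
\end{lem}
\bpf
Consider the random walk on $\hT$ that takes the step $\nu$ with probability
$\dim u[\nu]/\dim u$. It is symmetric, and its steps generate $\hT$. By
(\ref{fus}), the positive function $\mu\mapsto\dim V_\mu$ is harmonic at all
points of $n_0\lambda+\Gamma$, for some $n_0$. By (\ref{cone}), for large $n$
this set contains the $n/2$-neighbourhood of the segment from $n\lambda$ to
$3n\lambda$. Also, $2n\lambda+\Gamma$ contains the ball of radius $n$ about
$3n\lambda$.

By Donsker's invariance principle, the walk started at $n\lambda$ reaches this
ball before leaving that neighbourhood with a probability bounded below
independently of $n$. Optional stopping and the monotonicity of $\dim V_\mu$
give $\dim V_{2n\lambda}\le C\dim V_{n\lambda}$. Hence $\dim V_{n\lambda}$ grows
polynomially. By (\ref{cone}), $\dim V_\mu\le\dim V_{|\mu|\lambda}$. Finally, a
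product of $k$ coefficients of a fixed corepresentation is a sum of coefficients
of the $V_\mu$ with $|\mu|\le Ck$.
\epf

\section{Root vectors and the classification}

A \emph{root vector} is a non-zero $X\in\cU$ that raises weights by some
$\alpha\ne0$ and satisfies
\[
\Delta X=X\ot g+1\ot X,\qquad g\in T_\C.
\]
We call $\alpha$ its degree. Its adjoint is a root vector with the data
$(-\alpha,g^*)$. Since $X$ vanishes on $I^2$, $\alpha$ is a degree of $I/I^2$.
Moreover, $S^2X=gXg^{-1}$, so
\begin{equation}\label{self}
\alpha(g)=\alpha(\rho)\in(0,\infty)\setminus\{1\}.
\end{equation}

\begin{lem}\label{exist}
Every degree of $I/I^2$ is the degree of a root vector.
\end{lem}
\bpf
As $\cO$ is finitely generated and $\cO(T)$ is finitely presented, $I$ is a
finitely generated ideal. Hence a non-zero homogeneous component of $I/I^2$, of
degree $\alpha$, is a finitely generated module over $\cO(T)\ot\cO(T)$. It
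therefore has a one-dimensional quotient. This is a functional $X\ne0$ with
$X(axb)=\chi(a)X(x)\chi'(b)$, where $\chi,\chi'\in T_\C$. Extend $X$ by zero to
the other homogeneous components of $\cO$. All elements of non-zero degree lie
in $I$, so $\Delta X=X\ot\chi'+\chi\ot X$. Thus $\chi^{-1}X$ is a root vector.
\epf

\begin{pr}\label{dense}
An operator on a corepresentation that commutes with $T$ and with all root
vectors is an intertwiner.
\end{pr}
\bpf
The root vectors and $T_\C$ generate a Hopf $*$-algebra $\cU_0\subseteq\cU$. Its
annihilator is a Hopf $*$-ideal, and defines a quantum subgroup $H$ of $G$. The
intertwiners of $H$ are the operators commuting with $\cU_0$.

First, we show that the Woronowicz character $\rho_H$ of $H$ equals $\rho$. Its
imaginary powers are classical points of $G$, so $\rho_H\in T_\C$. Both
characters implement $S^2$ on $\cU_0$. By Lemma~\ref{exist}, the positive
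element $\zeta=\rho\rho_H^{-1}$ satisfies $\alpha(\zeta)=1$ for all degrees
$\alpha$ of $I/I^2$. If $V_\mu[\mu-\beta]\ne0$, then Proposition~\ref{decay}
shows that $-\beta$ is a degree of some $I^k/I^{k+1}$, and hence a sum of degrees
of $I/I^2$. Thus $\zeta$ is a scalar on each $V_\mu$. Since
$\Tr\rho=\Tr\rho^{-1}$ and $\Tr\rho_H=\Tr\rho_H^{-1}$, this scalar is $1$.

Now let $X\in\End_H(v)$. Put $z=V_{n\lambda}$, $y=z\ot v$, and
\[
Y=(\id\ot h)\big(y(1\ot X\ot1)y^*\big)\in\End_G(y),\qquad Z=Y-1\ot X .
\]
The entries $x_{ij}$ of $v(X\ot1)v^*-X\ot1$ lie in $I$, and
\[
\langle e_a\ot e_i,Z(e_{a'}\ot e_j)\rangle=\sum_bh(z_{ab}x_{ij}z_{a'b}^*).
\]
The $b$-th term is at most $\|x_{ij}\|\rho_b/d(z)$ in modulus. The
multiplicities in (\ref{m}) increase with $n$ to a summable limit. Hence the sum
of $\rho_b/d(z)$ over the vectors of depth greater than $R$ tends to zero as
$R\to\infty$, uniformly in $n$. Together with Proposition~\ref{decay}, this
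shows that the above entries of $Z$ tend to zero for $a,a'$ of bounded depth.
The operators $Z$ commute with $T$ and are uniformly bounded, so the same tail
estimate gives $\Tr(\rho Z^*Z)/d(z)\to0$.

But $Z$ is an $H$-intertwiner and $\rho=\rho_H$. Therefore also
$\Tr(\rho^{-1}Z^*Z)/d(z)\to0$. By the Schwarz inequality, the operators
\[
d(z)^{-1}(\Tr\ot\id)\big((\rho^{-1}\ot1)Y\big)
\]
converge to $X$. They are $G$-intertwiners by (\ref{ptr}), and hence so is $X$.
\epf

\begin{lem}\label{pair}
Let $X_1,X_2$ be linearly independent root vectors with the data
$(\alpha_i,g_i)$, and put $q_{ij}=\alpha_j(g_i)$. Then
$q_{12}q_{21}=q_{11}^{-a}$ for an integer $a\ge0$.
\end{lem}
\bpf
Say that $v_{ab}$ has right weight $\nu_b$. For $x\in I$, we have
$X_i(w_{cc}x)=X_i(x)$, and the weight of $e_c$ can be prescribed. Hence $X_1$
and $X_2$ remain independent on the elements of $I$ of right weight zero. Choose
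such elements $x_j$, of degree $\alpha_j$, with $X_i(x_j)=\delta_{ij}$. Then
$(gX_ig')(x_j)=\alpha_j(g)\delta_{ij}$ for $g,g'\in T_\C$.

Since $T_\C$ annihilates $I$, iterating the coproduct gives
\[
(X_{i_1}\cdots X_{i_k})(x_{j_1}\cdots x_{j_k})
=\sum_\sigma\ \prod_{l<l',\ \sigma(l)<\sigma(l')}q_{i_li_{l'}},
\]
where $\sigma$ runs over the permutations with $j_{\sigma(l)}=i_l$ for all $l$.
Up to reversing the word $j_1\ldots j_k$, this is the matrix of the $k$-th
quantum symmetriser. Its rank grows at most polynomially by
Lemma~\ref{growth}. In view of (\ref{self}), Rosso's result from
Subsection~\ref{facts} applies.
\epf

\begin{thm}\label{main}
Every toral and integral compact quantum group is a twisted $q$-deformation of a
compact connected Lie group whose maximal torus is the group of classical points.
\end{thm}
\bpf
Choose a maximal linearly independent family of root vectors $E_i$, with data
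$(\alpha_i,g_i)$, subject to $\alpha_i(\rho)>1$. Put $q_{ij}=\alpha_j(g_i)$, so
that $q_{ii}>1$. Every root vector is a linear combination of the $E_i$ and the
$E_i^*$.

Apply Lemma~\ref{pair} to $E_i$ and $E_j^*$, in both orders. It shows that
$\overline{q_{ji}}/q_{ij}$ is a non-positive power of $q_{ii}>1$ and also of
$q_{jj}^{-1}<1$. Hence it equals $1$. Applying the lemma to $E_i$ and $E_j$ as
well, we obtain
\begin{equation}\label{herm}
q_{ij}=\overline{q_{ji}},\qquad |q_{ij}|\le1\quad\text{for }i\ne j.
\end{equation}
The same argument applies to any two independent root vectors with
$\alpha(\rho)>1$.

By (\ref{herm}), the element $C_{ij}=E_iE_j^*-q_{ij}^{-1}E_j^*E_i$ satisfies
\[
\Delta C_{ij}=C_{ij}\ot g_ig_j^*+1\ot C_{ij}.
\]
Let $i\ne j$. Then $\alpha_i\ne\alpha_j$, because
$|\alpha_j(g_i)|\le1<\alpha_i(g_i)$. Suppose that $C_{ij}\ne0$, so that it is a
root vector. As $C_{ij}^*=C_{ji}$, we may assume that
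$(\alpha_i-\alpha_j)(\rho)>1$. Then (\ref{herm}) for the pair $E_i,C_{ij}$ gives
$q_{ii}/|q_{ij}|\le1$, which is false. Hence $C_{ij}=0$.

The functional $C_{ii}$ has degree zero and vanishes on $I^2$. Since $I/I^2$ has
no component of degree zero, it vanishes on $I$. It is therefore a twisted
derivation of the commutative algebra $\cO(T)$. As $g_ig_i^*\ne1$, it follows
that $C_{ii}=c_i(g_ig_i^*-1)$, with $c_i$ real. Thus $E_i'=E_i|g_i|^{-1/2}$
satisfies
\[
[E_i',E_i'^*]=c_iq_{ii}(|g_i|-|g_i|^{-1}),\qquad
|g_i|E_i'=q_{ii}E_i'|g_i|.
\]
The operator $E_i'$ is nilpotent on every corepresentation and non-zero on some.
Hence $c_i\ne0$, and the theory of unitary $U_q(\mathfrak{sl}_2)$-modules gives
the following. First, $c_i>0$, and we rescale $E_i$ to make $c_i=1$. Next,
$|g_i|=q_i^{-\alpha_i^\vee}$, where $q_i=q_{ii}^{-1/2}$ and
$\alpha_i^\vee:\hT\to\mathbb Z$ is a homomorphism. Finally, the reflection
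$\nu\mapsto\nu-\langle\nu,\alpha_i^\vee\rangle\alpha_i$ permutes the weights of
every corepresentation.

These reflections permute the weights of $u$, which generate $\hT$. Hence they
generate a finite group, and preserve an inner product. By (\ref{herm}),
$a_{ij}=\langle\alpha_j,\alpha_i^\vee\rangle\le0$ for $i\ne j$. Thus the
$\alpha_i$ form pairwise non-acute angles and lie in the open half-space
$\log\alpha(\rho)>0$, so they are linearly independent. Consequently, they are
the simple roots of a compact connected Lie group $K$ with maximal torus $T$.
Put $\tau_i=g_i|g_i|^{-1}$. Then (\ref{data}) follows from (\ref{self}) and
(\ref{herm}), and we have proved (\ref{rel}).

Every corepresentation is now an object of $\mathcal C$, compatibly with tensor
products. By Proposition~\ref{dense}, the corepresentations form a full
subcategory. By Lemma~\ref{cat}, their characters are the characters of a class
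of representations of $K$ closed under sums, summands, tensor products and
conjugation. This class contains a representation that is faithful on $T$, and
hence on $K$. Therefore it contains all representations of $K$, and the
subcategory is the whole of $\mathcal C$.
\epf

\section{The fibres of quantum Hopf fibrations}

An action of $G$ on a unital $C^*$-algebra $A$ is a coaction
$\Delta_R:A\to A\ot B$, where $B$ is a $C^*$-completion of $\cO(G)$. It is
\emph{free} if $(A\ot1)\Delta_R(A)$ spans a dense subspace of $A\ot B$
\cite{el}.

\begin{lem}\label{quot}
Assume that every non-zero quotient of $A$ has a classical point. If $G$ acts
freely on $A$, then $C(G)$ is a quotient of $A$.
\end{lem}
\bpf
For a classical point $\chi$, freeness makes $(\chi\ot\id)\circ\Delta_R:A\to B$
surjective. Hence the reduced $C^*$-algebra of $G$ is a quotient of $A$, and has
a character. By \cite{bmt}, it then coincides with $C(G)$.
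\epf

Let $\mathcal T$ be the Toeplitz algebra and $\mathcal K$ its ideal of compact
operators. The Heegaard quantum spheres are given by the algebras
$\mathcal T^{\ot n}/\mathcal K^{\ot n}$. For $n=2$ this is $C(S^3_{pq})$
\cite[Lemma 3.2]{hms}. The next result needs no assumption on zero divisors.

\begin{thm}\label{heeg}
Every compact quantum group acting freely on a Heegaard quantum sphere is
classical. In particular, $C(S^3_{pq})$ is not the $C^*$-algebra of a compact
quantum group.
\end{thm}
\bpf
An irreducible $*$-representation $\pi$ of $\mathcal T^{\ot n}$ is a tensor
product of characters and identity representations. The set $Z(\pi)$ of
classical points factoring through $\pi$ is the corresponding product of points
and circles. It is non-empty and determines $\pi$. By Lemma~\ref{quot}, $C(G)$
is separable, of type I, and inherits this property. By Lemma~\ref{kac}, it
suffices to prove that $t(v)=1$ for all $v$.

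Let $\pi$ be the representation on some $\cH_s$ from Section~2. For real
$\vartheta$, consider the automorphisms
\[
l_\vartheta(v_{ab})=\rho_a^{i\vartheta}v_{ab},\qquad
\sigma_\vartheta(v_{ab})=(\rho_a\rho_b)^{i\vartheta}v_{ab}.
\]
By (\ref{D}), $\pi\circ\sigma_\vartheta\cong\pi$. Classical points annihilate
$I$, so $Z(\pi\circ l_{2\vartheta})=Z(\pi\circ\sigma_\vartheta)=Z(\pi)$. Hence
every $l_\vartheta$ is implemented by a unitary $U$ on $\cH_s$.

As $l_\vartheta$ commutes with $\sigma$ and $\pi$ is irreducible, $UD_sU^*$ is a
multiple of $D_s$, and thus equal to it. Therefore $U$ preserves $\cH_s^0$, and
\[
(1\ot U)W_v(1\ot U^*)=t(v)^{-i\vartheta}W_v.
\]
Taking determinants gives $t(v)^{-i\vartheta\,r(v)\dim\cH_s^0}=1$ for all
$\vartheta$, so $t(v)=1$. The last assertion follows because a compact quantum
group acts freely on itself.
\epf

We turn to the Vaksman--Soibelman spheres $S_q^{2n+1}$, which include
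$S^3_q=SU_q(2)$. Recall their representation theory \cite{vs,hs}. The
irreducible $*$-representations of $C(S_q^{2n+1})$ form $n+1$ circles, indexed
by $0\le j\le n$. For $j=0$ they are the classical points. For $j\ge1$, the image
contains the compact operators, and its quotient by them is $C(S_q^{2j-1})$. For
$j=1$, the image is $\mathcal T$.

\begin{thm}\label{hopf}
A non-trivial integral compact quantum group acting freely on $C(S_q^{2n+1})$ is
either $U(1)$ or $SU_{q'}(2)$ with $0<|q'|<1$.
\end{thm}
\bpf
By Lemma~\ref{quot}, $C(G)$ is a quotient of $C(S_q^{2n+1})$. If it is
commutative, then $G$ is a connected compact group homeomorphic to a subset of
the circle, so $G=U(1)$. Otherwise, $C(G)$ has an infinite-dimensional
irreducible representation, and all classical points of the sphere factor
through it. Then $G$ is toral with $T=U(1)$. By Theorem~\ref{main}, $G$ is
$SU_{q'}(2)$ or $SO_{q'}(3)$.

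Restrict an infinite-dimensional irreducible representation of $C(SU_{q'}(2))$
to $C(SO_{q'}(3))$. The image is generated by the compact operators and the
square of the shift. It is commutative modulo the compacts, so this would be a
representation of the sphere with $j=1$. But all its Fredholm operators have even
index, so it is not $\mathcal T$. This excludes $SO_{q'}(3)$.
\epf

The algebra $C(SU_{q'}(2))$ has no irreducible representation that is
noncommutative modulo the compacts. Also, a compact group homeomorphic to a torus
is a torus. Combining these remarks with Theorems~\ref{hopf} and~\ref{main}, we
obtain:

\begin{cor}
Let $G$ be an integral compact quantum group.
\begin{enumerate}
\item If $C(G)\cong C(S_q^{2n+1})$ with $n\ge1$, then $n=1$ and
$G\cong SU_{q'}(2)$ for some $0<|q'|<1$.
\item If $C(G)\cong C(K_q)$ for a compact connected Lie group $K$, then $G$ is a
twisted $q$-deformation of a compact connected Lie group of the same rank.
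\end{enumerate}
\end{cor}

\begin{rem}\label{open}\rm
Integrality enters in two ways: through Hopf's lemma in Theorem~\ref{hw}, and
through the injectivity of multiplication by highest weight coefficients in
Section~3. We have not decided whether a toral compact quantum group is
automatically integral. A positive answer would remove this assumption from all
the results above.\hfill$\lozenge$
\end{rem}

\end{document}
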